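\documentclass[11pt]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm}
\usepackage{hyperref}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{example}{Example}
\newcommand{\E}{\mathbf{E}}
\newcommand{\OPT}{\mathrm{OPT}}
\newcommand{\Rev}{\mathrm{Rev}}
\newcommand{\cost}{\mathrm{cost}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\vv}{\bar\phi}
\newcommand{\cL}{\mathcal{L}}

\title{Optimal Sequential Auctions with Ex-post Participation:\\ Virtual Values and Their Complexity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We characterize all revenue-optimal mechanisms for selling $k$ items over $k$ days to $m$ bidders who learn their values day by day and must receive non-negative utility on every day. The values are independent and may have any distributions with finite means. An optimal auction keeps one weight per bidder, which the bidder moves by his own report, and gives each item to a bidder with the highest positive virtual value. The virtual values come from a weighted form of Myerson's formula and are ironed separately for each bidder. This sharpens the single-bidder characterization of Ashlagi, Daskalakis and Haghpanah and replaces their multi-bidder characterization, which we show to be incorrect. We also show that no characterization can give an algorithm polynomial in $m$, $k$ and $1/\epsilon$ unless P${}={}$PSPACE. It is PSPACE-hard even to find the first day's allocation of a $(1-\epsilon)$-optimal mechanism, with two-point distributions and two active bidders per day.
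\end{abstract}

\section{Introduction}

Who should win today's item when the same bidders will be back tomorrow? If there is only one item, Myerson's answer~\cite{My81} is to turn each bid into a virtual value and pick the highest positive one. Over several days the seller has another instrument. She can charge a bidder more today and promise him better treatment later. Ex-post individual rationality limits this instrument, since a bidder can never be charged more than the day's allocation is worth to him.

Ashlagi, Daskalakis and Haghpanah~\cite{ADH16} analyzed this problem through the utility promised to each bidder. For one bidder they reduced it to a nested sequence of static problems. For several bidders they proposed the same recursion, with each bidder's next promise determined by the current state and his own report. However, the seller may gain by letting one bidder's promise depend on another bidder's report.

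\begin{example}\label{ex}
There are two days and two bidders. On day 1, bidder $A$ has value $0$ and bidder $B$ has a value uniform on $\{2,3\}$. On day 2, both have values uniform on $\{2,3\}$. Running Myerson's auction twice earns $2+5/2=9/2$, and we will see that the mechanism of~\cite{ADH16} earns no more.

Now let the higher bid win on day 2, with ties going to a bidder who holds \emph{priority}, and charge the winner the lowest bid in $\{2,3\}$ with which he would still win. This earns $5/2$. The priority holder has expected utility $1/4$ and the other bidder has none. On day 1, sell to $B$ in any case. If he reports $3$, charge $9/4$ and give him priority. If he reports $2$, charge $2$ and give priority to $A$. Bidder $B$ is indifferent between the reports and never pays more than his value. The revenue is $37/8>9/2$.
\end{example}

\paragraph{Results.}
Our main result, Theorem~\ref{thm:main}, gives necessary and sufficient conditions for optimality, for any number of bidders and days and any independent values with finite means. Each bidder has a weight $\lambda$, initially $1$. On each day the seller announces for him a non-increasing function $\mu\ge0$ with $\E\mu(v)\le\lambda$, and his report $a$ changes his weight to $\mu(a)$. If his value $v$ has a density $f$, his virtual value is the ironed version of
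\begin{equation}\label{eq:density}
\phi(a)=a-\frac{\E\big[(\lambda-\mu(v))\one\{v>a\}\big]}{f(a)} .
\end{equation}
Myerson's formula is the case $\lambda=1$, $\mu=0$. The functions $\mu$ solve a convex recursion whose only unknowns on a given day are $m$ monotone functions of one variable, and whose value is the optimal revenue. Every optimal mechanism sells to a bidder with the highest positive virtual value. It leaves a bidder no utility until his weight reaches zero, and from then on his virtual value is his true value. The remaining conditions of the theorem say which ways of breaking ties are optimal.

With such a description in hand, one would like to compute it in time polynomial in the numbers of bidders and days and in the inverse accuracy $1/\epsilon$. Theorem~\ref{thm:hard} rules this out unless P${}={}$PSPACE. Both estimating the optimal revenue and finding the first day's allocation of a $(1-\epsilon)$-optimal mechanism are PSPACE-hard for an inverse polynomial $\epsilon$. The recursion estimates the revenue in polynomial space, so the bound for that problem is tight. The hardness requires $m$ to grow, since for fixed $m$ there is a fully polynomial time approximation scheme (Appendix~\ref{app}). It says nothing about constant $\epsilon$.

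\paragraph{Our Approach.}
A bidder's weight is the cost to the seller of promising him one more unit of utility. The bidder is risk neutral and does not see the other reports of the day when he makes his own. The seller can therefore move his promise freely across those reports, as she does for $A$ in Example~\ref{ex}. So the promise may depend on the other reports, but its marginal cost need not. We make this precise by writing the revenue of an allocation rule as an infimum over weights and applying a minimax theorem. Once the weights are fixed, the days separate into static problems that ironing solves.

For the lower bound we use the characterization to design instances. A bidder's weight can record a coin toss or a fractional decision, and competition with another bidder can test a linear inequality among the recorded numbers. This suffices to run the interactive proof for quantified Boolean formulas inside the auction.

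\paragraph{Related Work.}
We use the model of~\cite{ADH16}, whose journal version~\cite{ADH23} treats a single buyer. Mirrokni, Paes Leme, Tang and Zuo~\cite{MPTZ16} independently found a one-dimensional state and an approximation scheme for one buyer. Papadimitriou, Pierrakos, Psomas and Rubinstein~\cite{PPPR} showed that dynamic mechanisms can beat repeated static ones by an unbounded factor. They also proved NP-hardness for deterministic mechanisms with correlated values. Our lower bound is for randomized mechanisms with independent values.

The closest structural result is that of Mirrokni et al.~\cite{MPTZ19}, who show that optimal dynamic auctions maximize a virtual welfare. They require truthfulness against every sequence of reports of the other bidders, which is a different design problem. Their virtual values depend on the whole bid profile and are ironed jointly. Liu and Psomas~\cite{LP18} use duality to bound the optimal revenue in our model. Their bound for independent days is the value of one choice of weights, which stay at $1$ until a fixed day and then drop to $0$. We show that the best choice gives the revenue exactly.

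Using multipliers in place of promised utilities as the state is an established method in dynamic contracting~\cite{MM19,MPS12}, and we borrow it. The ironing argument is Myerson's, in the revenue-curve form of Bulow and Roberts~\cite{BR89}. Lemma~\ref{lem:cover} recasts Shen's version~\cite{Shen} of Shamir's protocol~\cite{Shamir} as a linear program.

\section{Preliminaries}\label{sec:prelim}

One item is sold on each day $t=1,\dots,k$. At the start of day $t$, bidder $\kappa\in\{1,\dots,m\}$ learns his value $v^\kappa_t$. It is drawn from a known distribution on $[0,\infty)$ with finite mean, and all values are independent. Past reports are public. We write $v_t$ for the profile of day $t$ and $v_{\le t}$ for the history.

A mechanism consists of Borel allocation probabilities $x^\kappa_t(v_{\le t})\ge0$, with $\sum_\kappa x_t^\kappa\le1$, and payments $p^\kappa_t(v_{\le t})\in\mathbb R$. It is \emph{ex-post individually rational} if the \emph{stage utility} $s^\kappa_t=v_t^\kappa x_t^\kappa-p^\kappa_t$ is non-negative at every history. Let $U^\kappa_t(v_{\le t})=\E[\sum_{\tau>t}s^\kappa_\tau\mid v_{\le t}]$, which we assume finite. Conditional expectations are integrals over the remaining values, so they are defined at every history.

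Fix a day $t$, a history $v_{<t}$ and a bidder $\kappa$. Dropping these indices, define
\[
X(a)=\E[x^\kappa_t\mid v_{<t},v^\kappa_t=a],\qquad
u(a)=\E[s^\kappa_t+U^\kappa_t\mid v_{<t},v^\kappa_t=a],\qquad
w(a)=\int_0^aX .
\]
We call $X$ the \emph{interim rule}. The mechanism is \emph{periodic incentive compatible} if always $u(a)\ge u(a')+(a-a')X(a')$. By Myerson's lemma~\cite{My81}, this holds exactly when $X$ is non-decreasing and $u=u(0)+w$. A mechanism with both properties is \emph{feasible}. Its revenue is
\begin{equation}\label{eq:rev}
\Rev=\sum_t\E[v_t\cdot x_t]-\sum_\kappa U^\kappa_0 ,
\end{equation}
and $\OPT$ is the supremum of $\Rev$ over feasible mechanisms. An allocation rule for one day is \emph{monotone} if all its interim rules are non-decreasing. An \emph{allocation process} specifies a monotone rule after every history.

\subsection{Reports of Probability Zero}

\begin{lemma}\label{lem:null}
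Let $x$ be an allocation rule for one day. For each $\kappa$, let $\tilde X^\kappa:[0,\infty)\to[0,1]$ be a Borel function that agrees with its interim rule almost surely. Then $x$ can be changed on a null set so that the interim rules are exactly $\tilde X^\kappa$.
\end{lemma}
\begin{proof}
Call a report exceptional if the two functions disagree there. If only bidder $\kappa$ makes an exceptional report $a$, give him the item with probability $\tilde X^\kappa(a)$ and give the others nothing. If several bidders do, keep the item. Whatever one bidder reports, the other reports are almost surely not exceptional, so his interim rule is $\tilde X^\kappa$.
\end{proof}

We allow all reports in $[0,\infty)$. Nothing changes if reports are confined to an interval or a finite set $I$ of probability one, because a feasible mechanism on such sets can be extended. Extend $u$ by $u(a)=\max\big(0,\sup_{a'\in I}\{u(a')+(a-a')X(a')\}\big)$. Treat a report $a\notin I$ as exceptional, with $\tilde X(a)=u'(a+)$ and stage utility $u(a)$, and stop selling afterwards.

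\section{Optimal Dynamic Mechanisms}

\subsection{Weighted Virtual Values}

Consider one bidder on one day, with value $v$. A \emph{price} is a half-line $A=[p,\infty)$ or $(p,\infty)$ of accepting values, where $p\in[0,\infty]$.

\begin{definition}[Updates and virtual values]\label{def:vv}
An \emph{update} for a weight $\lambda\ge0$ is a non-increasing function $\mu\ge0$ with $\E\mu(v)\le\lambda$. Associate with each price $A$ the point $(q(A),R(A))$, where
\[
q(A)=\Pr[v\in A],\qquad R(A)=\E\big[v\,\one\{v\in A\}\big]-\E\big[(\lambda-\mu(v))(v-p)^+\big].
\]
Let $\bar R$ be the least concave function on $[0,1]$ above these points. A price is \emph{undominated} if its point lies on the graph of $\bar R$. Write $v=Q(\theta)$, with $Q$ the quantile function and $\theta$ uniform on $[0,1]$. The \emph{virtual value} is $\vv(v)=\bar R'(1-\theta)$.
\end{definition}

If $w\ge0$ is non-decreasing and integrable, Chebyshev's association inequality gives
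\begin{equation}\label{eq:cheb}
0\le\E[\mu(v)w(v)]\le\lambda\,\E w(v).
\end{equation}
In particular $R$ is finite. Both $q$ and $R$ are continuous along monotone sequences of prices, so the set of points is compact. Hence $\bar R$ is continuous, and $\bar R(0)=0$. No $q(A)$ lies strictly inside the range of quantiles of an atom, so $\bar R$ is linear on that range. Thus $\vv$ is an almost surely defined, non-decreasing function of $v$, and
\begin{equation}\label{eq:area}
\E\big[\vv(v)\one\{v\in A\}\big]=\bar R(q(A)).
\end{equation}
When there is a density, the slope of the unironed curve is~\eqref{eq:density}. When $\lambda=0$ we have $\vv(v)=v$.

Now take all bidders on day $t$, with weights $\lambda\in\mathbb R^m_+$. Let $\mu^\kappa\ge0$ be functions with $\E\mu^\kappa(v^\kappa)\le\lambda^\kappa$, each either bounded or an update. Write $\mu(v)=(\mu^1(v^1),\dots,\mu^m(v^m))$. For a monotone rule $x$ put
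\[
L_t(x;\lambda,\mu)=\E[v\cdot x(v)]-\sum_\kappa\E\big[(\lambda^\kappa-\mu^\kappa(v^\kappa))\,w^\kappa(v^\kappa)\big],
\qquad V_t(\lambda,\mu)=\sup_xL_t(x;\lambda,\mu).
\]

\begin{lemma}\label{lem:static}
If every $\mu^\kappa$ is an update, then for every monotone rule $x$,
\[
L_t(x;\lambda,\mu)\le\E\Big[\sum_\kappa\vv^\kappa(v^\kappa)x^\kappa(v)\Big]\le\E\max\big(0,\vv^1(v^1),\dots,\vv^m(v^m)\big)=V_t(\lambda,\mu).
\]
The first inequality is tight exactly when, for each $\kappa$, the price $\{X^\kappa>y\}$ is undominated for almost every $y\in[0,1]$.
\end{lemma}
\begin{proof}
A non-decreasing interim rule is a lottery over prices: $X=\int_0^1\one_{A(y)}dy$ with $A(y)=\{X>y\}$. Correspondingly $w(a)=\int_0^1(a-p(y))^+dy$. The bidder's contribution to $L_t$ is therefore
\[
\int_0^1R(A(y))\,dy\le\int_0^1\bar R(q(A(y)))\,dy=\E[\vv X],
\]
by~\eqref{eq:area}. This proves the first inequality and its equality case. The second inequality holds pointwise.

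To attain the bound, give the item to the bidder with the highest positive virtual value, breaking ties by index. Each interim rule $X^*$ is then a non-decreasing function of $\vv$. So $q_y=\Pr[X^*(v)>y]$ is not interior to a linear piece of $\bar R$. It follows that $(q_y,\bar R(q_y))$ is an extreme point of the convex hull of our compact set, and hence is the point of some price. Let $A(y)$ be the intersection of all such prices, which has the same point. The lottery over the $A(y)$ has a non-decreasing interim rule that equals $X^*$ almost surely. Lemma~\ref{lem:null} gives a monotone rule with these interim rules, and for it both inequalities are tight.
\end{proof}

\begin{definition}[Weighted revenue functions]\label{def:Phi}
Let $\Phi_{k+1}=0$. For $t=k,\dots,1$ and $\lambda\in\mathbb R^m_+$, let
\begin{equation}\label{eq:Phi}
\Phi_t(\lambda)=\min_{\mu^1,\dots,\mu^m}\ \E\Big[\max\big(0,\vv^1(v_t^1),\dots,\vv^m(v_t^m)\big)+\Phi_{t+1}\big(\mu^1(v_t^1),\dots,\mu^m(v_t^m)\big)\Big],
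\end{equation}
where $\mu^\kappa$ ranges over the updates for $\lambda^\kappa$.
\end{definition}

\begin{lemma}\label{lem:Phi}
Each $\Phi_t$ is bounded, convex, and Lipschitz in $\lambda^\kappa$ with constant $\sum_{\tau\ge t}\E v^\kappa_\tau$. The minimum in~\eqref{eq:Phi} is attained by a Borel function of $\lambda$. Moreover,
\begin{equation}\label{eq:anymu}
V_t(\lambda,\mu)+\E\Phi_{t+1}(\mu(v_t))\ge\Phi_t(\lambda)
\end{equation}
for all bounded $\mu^\kappa\ge0$ with $\E\mu^\kappa\le\lambda^\kappa$, monotone or not.
\end{lemma}
\begin{proof}
We use backward induction. By Lemma~\ref{lem:static}, the objective in~\eqref{eq:Phi} is $V_t(\lambda,\mu)+\E\Phi_{t+1}(\mu(v_t))$. It is bounded by~\eqref{eq:cheb}. It is jointly convex in $(\lambda,\mu)$ because $V_t$ is a supremum of affine functions. So $\Phi_t$ is bounded and convex.

Write $\mu^\kappa=\lambda^\kappa\nu^\kappa$, where $\nu^\kappa$ is an update for weight $1$. Keep $\nu$ fixed and change $\lambda^\kappa$ by $d$. By~\eqref{eq:cheb}, $V_t$ changes by at most $|d|\,\E v_t^\kappa$. The second term changes by at most $|d|\sum_{\tau>t}\E v_\tau^\kappa$. This gives the Lipschitz bound.

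An update for weight $1$ satisfies $\nu(a)\le1/\Pr[v\le a]$. By Helly's selection theorem and Fatou's lemma, these updates form a compact metrizable space under convergence in probability. Each $L_t(x;\cdot)$ is lower semicontinuous in $(\lambda,\nu)$ by Fatou's lemma, and so is $V_t$. The second term is continuous by bounded convergence. A lower semicontinuous function on the product of a metrizable space and a compact metrizable space has a Borel minimizer in its second argument~\cite[Proposition 7.33]{BS78}. We take versions of the minimizing updates that are jointly Borel in $\lambda$ and the report.

For~\eqref{eq:anymu}, let $\mu^*$ be the non-increasing rearrangement of $\mu^\kappa\circ Q$ on $[0,1]$. Then $\tilde\mu(v)=\E[\mu^*(\theta)\mid v]$ is an update. Replace $\mu^\kappa$ by $\tilde\mu$. Since $w^\kappa$ is non-decreasing, the rearrangement inequality gives $\E[\tilde\mu w^\kappa]\le\E[\mu^\kappa w^\kappa]$, so $V_t$ does not increase. Rearranging preserves the distribution of $\mu^\kappa$, and the bidders are independent, so by Jensen's inequality the second term does not increase either. Doing this for every bidder proves~\eqref{eq:anymu}.
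\end{proof}

\subsection{Revenue and Payments}

A \emph{weight process} starts from $\lambda_0=\one=(1,\dots,1)$. After each history $v_{<t}$ it chooses functions $\mu_t^\kappa\ge0$ with $\E\mu_t^\kappa\le\lambda_{t-1}^\kappa$, and sets $\lambda^\kappa_t=\mu^\kappa_t(v^\kappa_t)$. We use two kinds: uniformly bounded processes, and processes \emph{made of updates}. For an allocation process $x$, let $\cL(x,\lambda)=\sum_t\E L_t(x_t;\lambda_{t-1},\mu_t)$. In the next lemma, $\E\mu^\kappa_t$ is taken given $v_{<t}$.

\begin{lemma}\label{lem:identity}
For every feasible mechanism and every weight process of either kind,
\begin{equation}\label{eq:identity}
\Rev=\cL(x,\lambda)-\sum_{t,\kappa}\E\Big[\lambda_t^\kappa s_t^\kappa+\big(\lambda^\kappa_{t-1}-\E\mu^\kappa_t\big)u^\kappa_t(0)\Big]\le\cL(x,\lambda).
\end{equation}
\end{lemma}
\begin{proof}
Fix $\kappa$ and $v_{<t}$. Since $U_{t-1}=\E u$ and $u=u(0)+w$,
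\[
\lambda_{t-1}U_{t-1}=\E[\mu_tu]+(\lambda_{t-1}-\E\mu_t)\,u(0)+\E[(\lambda_{t-1}-\mu_t)w].
\]
The function $\mu_t$ involves only the bidder's own report, so $\E[\mu_tu]=\E[\lambda_t(s_t+U_t)\mid v_{<t}]$. Take expectations, sum over $t$ and $\kappa$, and substitute in~\eqref{eq:rev}. All terms are integrable. This is clear for bounded weights. For updates, the three terms on the right are non-negative by~\eqref{eq:cheb}, so integrability follows by induction from $U_0<\infty$.
\end{proof}

The next lemma constructs the best payments for a given allocation process.

\begin{lemma}\label{lem:pay}
For every allocation process $x$ there is a feasible mechanism that allocates according to $x$ almost surely and has revenue $\inf_\lambda\cL(x,\lambda)$, where $\lambda$ ranges over bounded weight processes. It gives each bidder at most $\sum_t\E v_t^\kappa$ in expected utility, and no more than any feasible mechanism with allocation process $x$ does.
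\end{lemma}
\begin{proof}
For each bidder let $U_k=0$, and define backwards, at each history $v_{<t}$,
\[
g(a)=\E[U_t\mid v_{<t},v^\kappa_t=a]-w(a),\qquad b=\max\big(0,\operatorname{ess\,sup}g(v^\kappa_t)\big),\qquad U_{t-1}=b+\E w(v^\kappa_t).
\]
By induction $U_{t-1}\le\sum_{\tau\ge t}\E v^\kappa_\tau$. After a report $a$ with $g(a)\le b$, set the bidder's payment so that his stage utility is $b-g(a)$. After any other report, give him stage utility $b+w(a)$ and stop selling after that day. Such reports have probability zero, so they do not affect the other bidders' interim utilities or the earlier values of $U$. In both cases $u(a)=b+w(a)$, and the mechanism is feasible. Any feasible mechanism satisfies $u(0)\ge0$ and $u(0)+w(a)\ge\E[U_t\mid v_{<t},v^\kappa_t=a]$ with its own $U_t$. By backward induction its continuation utilities are at least ours.

By Lemma~\ref{lem:identity}, it remains to find bounded weights that make the sum in~\eqref{eq:identity} arbitrarily small. Fix $\epsilon>0$ and go forward in time. If $b>0$, the set $H=\{a:b-\epsilon<g(a)\le b\}$ has positive probability. Put $\mu_t=\lambda_{t-1}\one_H/\Pr[H]$ if $b>0$ and $\Pr[H]\ge\delta_t$, and put $\mu_t=0$ otherwise. Then $\E[\lambda_ts_t]\le\epsilon$. Also
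\[
\E[(\lambda_{t-1}-\E\mu_t)\,b]\le\E\big[\lambda_{t-1}\,b\,\one\{0<\Pr[H]<\delta_t\}\big],
\]
which is at most $\epsilon$ for a small enough constant $\delta_t>0$, by dominated convergence. The sum is then at most $2km\epsilon$.
\end{proof}

\subsection{Characterization of the Optimal Mechanisms}

\begin{theorem}\label{thm:main}
For any number of bidders and days, and any independent values with finite means, an optimal mechanism exists and $\OPT=\Phi_1(\one)$. The optimal mechanisms are characterized as follows.
\begin{enumerate}
\item[0.] (Pre-processing) For $t=k,\dots,1$, fix Borel minimizers in~\eqref{eq:Phi}. Set $\lambda_0=\one$.
\item[1.] On day $t$, let $\mu_t$ be the minimizer at $\lambda_{t-1}$ and let $\vv_t^\kappa$ be the resulting virtual values. After the reports, set $\lambda^\kappa_t=\mu^\kappa_t(v_t^\kappa)$.
\item[2.] A feasible mechanism is optimal if and only if, almost surely on every day:
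\begin{enumerate}
\item its allocation maximizes $\sum_\kappa\vv_t^\kappa(v_t^\kappa)\,x_t^\kappa$;
\item each bidder's interim rule is a lottery over undominated prices, and $u^\kappa_t(0)=0$ whenever $\E\mu^\kappa_t<\lambda^\kappa_{t-1}$;
\item each bidder with $\lambda_t^\kappa>0$ has stage utility zero.
\end{enumerate}
\end{enumerate}
In particular, $\OPT$ is the minimum of $\sum_t\E\max(0,\vv^1_t,\dots,\vv^m_t)$ over weight processes made of updates.
\end{theorem}

\begin{proof}
Along the weights of Step 1, the recursion~\eqref{eq:Phi} telescopes to $\sum_t\E V_t=\Phi_1(\one)$. Lemma~\ref{lem:identity} then gives, for every feasible mechanism,
\[
\Phi_1(\one)-\Rev=\sum_t\E[V_t-L_t]+\sum_{t,\kappa}\E\Big[\lambda_t^\kappa s_t^\kappa+\big(\lambda^\kappa_{t-1}-\E\mu^\kappa_t\big)u^\kappa_t(0)\Big].
\]
Every term is non-negative. By Lemma~\ref{lem:static}, they all vanish exactly when (a)--(c) hold. It therefore suffices to find a feasible mechanism with revenue at least $\Phi_1(\one)$. The last assertion then follows from Lemmas~\ref{lem:static} and~\ref{lem:identity}.

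We first make the allocation processes into a compact set. Represent a process by the functions $x_t(v_{\le t})$ and the slopes $Y_t^\kappa(v_{<t},a)\in[0,1]$ of the functions $w^\kappa_t$. Regard these as elements of $L^2$, using the measure $e^{-a}da$ for the variable $a$. Let $\mathcal X$ be the set of tuples $(x,Y)$ such that, for almost every history:
\begin{itemize}
\item $x_t\ge0$ and $\sum_\kappa x^\kappa_t\le1$ almost surely;
\item for each bidder, $w(a)=\int_0^aY$ is convex, and the interim rule of $x_t$ is almost surely a subgradient of $w$.
\end{itemize}
Every allocation process gives such a tuple. Conversely, every tuple comes from an allocation process. To see this, allocate nothing wherever the first condition fails and at the null set of exceptional histories. Then apply Lemma~\ref{lem:null}, replacing the interim rule by the right derivative of $w$ wherever it is not a subgradient. The set $\mathcal X$ is bounded, convex, and closed under almost everywhere limits. Hence it is weakly compact in $L^2$.

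For a bounded weight process, $\cL$ is linear in $(x,Y)$. The coefficient of $x_t$ is $v_t$. The coefficient of $Y^\kappa_t(v_{<t},a)$, with respect to $da$, is at most a constant times $\Pr[v^\kappa_t>a]$ in absolute value. These coefficients are integrable and the elements of $\mathcal X$ are uniformly bounded, so $\cL(\cdot,\lambda)$ is weakly continuous on $\mathcal X$. The bounded weight processes form a convex set, and $\cL(x,\cdot)$ is affine on it.

The Kneser--Fan minimax theorem~\cite{Fan} applies to a concave--convex function on a product of convex sets when the first set is compact and the function is upper semicontinuous on it. It yields
\[
\max_{x\in\mathcal X}\inf_\lambda\cL(x,\lambda)=\inf_\lambda\max_{x\in\mathcal X}\cL(x,\lambda).
\]
By Lemma~\ref{lem:pay}, the left side is the revenue of a feasible mechanism.

For the right side, fix a bounded $\lambda$. The one-day version of $\mathcal X$ is weakly compact in a separable space, so it has a countable dense subset. After each history, choose the first rule in that subset whose $L_t$ is within $\epsilon$ of $V_t$. This is a measurable choice. Letting $\epsilon\to0$ gives $\max_x\cL(x,\lambda)\ge\sum_t\E V_t(\lambda_{t-1},\mu_t)$. By~\eqref{eq:anymu}, this sum is at least $\sum_t\E[\Phi_t(\lambda_{t-1})-\Phi_{t+1}(\lambda_t)]=\Phi_1(\one)$.
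\end{proof}

Postponing all stage utilities to the last day shifts each function $u$ by a constant and preserves feasibility and revenue. So, as in~\cite{ADH16}, some optimal mechanism charges each bidder the full value of his allocation on all days but the last.

\subsection{Two-point Distributions}

Suppose a value is low, equal to $a$, with probability $\pi$, and high, equal to $a+\Delta$, otherwise. The hull in Definition~\ref{def:vv} is spanned by the origin and the prices $[a+\Delta,\infty)$ and $[a,\infty)$. Hence
\begin{equation}\label{eq:two}
\vv(a+\Delta)=a+\Delta,\qquad \vv(a)=a-\frac{1-\pi}{\pi}\,\Delta\,\big(\lambda-\mu(a+\Delta)\big).
\end{equation}
A bidder whose value is surely $0$ has virtual value $0$, and his weight cannot increase.

\begin{example}[Example~\ref{ex}, continued]
On day 1, keep $A$'s weight at $1$, and send $B$'s weight to $2$ after a low report and to $0$ after a high one. On day 2 set all updates to zero. By~\eqref{eq:two}, the expected highest virtual value is $2$ on day 1 and $\frac94+\frac14(\frac12\cdot1+\frac12\cdot2)$ on day 2. The total is $37/8$, so the mechanism of Example~\ref{ex} is optimal.

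In the mechanism of~\cite[Section 3.3]{ADH16}, bidder $A$'s expected utility on day 2 is a function of his own first report. It is therefore a constant $c$. We claim that every feasible mechanism with this property earns at most $9/2$.

A bidder who wins with probability $y$ at the profile $(2,2)$ on day 2 has $X(2)\ge y/2$, and so has expected utility at least $y/4$ on that day. If the two expected utilities on day 2 sum to $z$, the expected surplus of that day is thus at most $\frac94+\min(\frac12,2z)$. Let $X$ and $u$ be $B$'s first-day allocation and total expected utility when he reports $2$. His total expected utility when he reports $3$ is at least $u+X$. The total surplus is at most
\[
\big(\tfrac32+X\big)+\tfrac94+\tfrac12\cdot2(c+u)+\tfrac12\cdot\tfrac12=4+X+c+u .
\]
The bidders keep at least $c+u+X/2$. The revenue is at most $4+X/2\le9/2$, as claimed. The multi-agent characterization in~\cite{ADH16}, which is asserted for discrete distributions as well, therefore fails with two bidders and two days.
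\end{example}

\section{The Complexity of the Multi-agent Problem}

In this section distributions have finite supports and are given explicitly by rational numbers. We first encode a quantified Boolean formula in a covering program, and then encode the program in the weights of an auction.

\subsection{A Covering Program}

\begin{definition}
A \emph{covering program} has ordered variables $z_1,\dots,z_n$ and a list of clauses $C_1,\dots,C_M$, which are sets of variables. Each variable is a \emph{coin} or a \emph{decision}. The coins are independent and uniform on $\{0,2\}$. A decision $z_j$ has a positive integer unit cost $b_j$, and a \emph{policy} chooses it in $[0,1]$ as a function of the earlier coins. Let
\[
\cost=\min_{\text{policies}}\ \E\Big[\sum_{\text{decisions }j}b_jz_j+\sum_{g=1}^M\Big(1-\sum_{j\in C_g}z_j\Big)^+\Big]\le M .
\]
We call $\sum_{j\in C_g}z_j$ the \emph{coverage} of $C_g$, and the corresponding term above its \emph{penalty}.
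\end{definition}

\begin{lemma}\label{lem:cover}
From a quantified $3$-CNF formula one can compute in polynomial time a covering program, with polynomially bounded unit costs, and a number $K$ such that $\cost\le K$ if the formula is true and $\cost\ge K+\frac12$ if it is false.
\end{lemma}
\begin{proof}
Let the formula have variables $Y_1,\dots,Y_d$. Start from the constant polynomial $1$. Multiply it in turn by the multilinear indicator of each clause of the formula. Then process the quantifiers from the innermost outwards. A universal quantifier on $Y_i$ maps $P$ to $P|_{Y_i=0}P|_{Y_i=1}$, and an existential one maps it to $1-(1-P|_{Y_i=0})(1-P|_{Y_i=1})$. After each of these operations apply, for $i=1,\dots,d$, the linearization $P\mapsto(1-Y_i)P|_{Y_i=0}+Y_iP|_{Y_i=1}$.

Let $T$ be the total number of operations. Work over a field $\mathbb F$ of size $2^\beta$, where $4(T+1)\le2^\beta<8(T+1)$. Number the polynomials backwards as $P_T=1,P_{T-1},\dots,P_0$. Each has degree at most $2$ in every variable, and $P_0$ is the constant truth value of the formula.

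Let $\mathcal S$ be the set of univariate polynomials over $\mathbb F$ of degree at most $2$. Each operation has the form $P_{\ell-1}(\rho)=\Gamma_\ell(\rho,\sigma)$. Here $\sigma\in\mathcal S$ is the restriction of $P_\ell$ to the line through $\rho$ in some coordinate direction $i_\ell$. The function $\Gamma_\ell$ is explicit, is defined for all $\sigma\in\mathcal S$, and reads at most three coordinates of $\rho$.

Let $r_1,\dots,r_T$ be independent and uniform in $\mathbb F$. Put $\rho^0=0$, and obtain $\rho^\ell$ from $\rho^{\ell-1}$ by setting coordinate $i_\ell$ to $r_\ell$. Let $\sigma_\ell$ be the restriction of $P_\ell$ through $\rho^{\ell-1}$ in direction $i_\ell$. It depends only on $r_1,\dots,r_{\ell-1}$, and
\begin{equation}\label{eq:chain}
\Gamma_1(0,\sigma_1)=P_0,\qquad \sigma_\ell(r_\ell)=\Gamma_{\ell+1}(\rho^\ell,\sigma_{\ell+1})\ \ (\ell<T),\qquad\sigma_T=1 .
\end{equation}

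\emph{The program.} For $\ell=1,\dots,T$ in order, introduce a decision $z_{\ell,\sigma}$ of unit cost $1$ for every $\sigma\in\mathcal S$, and then $\beta$ coins that encode $r_\ell$. Follow each coin $\xi$ by a decision $\bar\xi$ of unit cost $T$, and add $T$ copies of the clause $\{\xi,\bar\xi\}$. The other clauses are the following.
\begin{itemize}
\item The first clause is $\{z_{1,\sigma}:\Gamma_1(0,\sigma)=1\}$, and the last is $\{z_{T,1}\}$.
\item For $\ell<T$, at most $4\beta$ coins determine $r_\ell$ and the coordinates of $\rho^\ell$ read by $\Gamma_{\ell+1}$. For every assignment $\omega$ to these coins and every $a\in\mathbb F$ there is a clause $(\ell,\omega,a)$. With $r_\ell$ and $\rho^\ell$ evaluated under $\omega$, it contains each $z_{\ell,\sigma}$ with $\sigma(r_\ell)=a$ and each $z_{\ell+1,\sigma}$ with $\Gamma_{\ell+1}(\rho^\ell,\sigma)\ne a$. For each of these coins $\xi$, it also contains $\xi$ if $\omega(\xi)=0$, and $\bar\xi$ if $\omega(\xi)=2$.
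\end{itemize}
The program has polynomial size. Let $K=T+T^2\beta/2$.

\emph{True formulas.} Set $z_{\ell,\sigma_\ell}=1$ and $\bar\xi=\one\{\xi=0\}$, and set all other decisions to $0$. A clause whose $\omega$ differs from the actual coins is covered by some $\xi$ or $\bar\xi$. The remaining clauses are covered by~\eqref{eq:chain}. The expected cost is $K$.

\emph{False formulas.} Fix any policy. Let $J$ be the sum of $\bar\xi$ over the coins with $\xi=2$. The decisions $\bar\xi$ and the clauses $\{\xi,\bar\xi\}$ together cost $T^2\beta/2+T\,\E J$. Write $Z_\ell=\sum_\sigma z_{\ell,\sigma}$ and $\theta_\ell=z_{\ell,\sigma_\ell}$. Let $e_\ell$ be the sum of $z_{\ell,\sigma}$ over those $\sigma\ne\sigma_\ell$ with $\sigma(r_\ell)=\sigma_\ell(r_\ell)$. The $z_{\ell,\sigma}$ are chosen before $r_\ell$, and distinct elements of $\mathcal S$ agree at no more than two points. Hence $\E e_\ell\le2\,\E Z_\ell/|\mathbb F|$.

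Consider $T+1$ clauses: the first, the last, and for each $\ell<T$ the clause with the actual $\omega$ and $a=\sigma_\ell(r_\ell)$. By~\eqref{eq:chain} and $P_0=0$, their total coverage is at most
\[
(Z_1-\theta_1)+\theta_T+\sum_{\ell<T}(\theta_\ell+e_\ell+Z_{\ell+1}-\theta_{\ell+1}+J)\le\sum_\ell(Z_\ell+e_\ell)+TJ .
\]
Their total penalty is at least $T+1$ minus this amount. Let $D$ be the expected cost of the policy minus $T^2\beta/2$. Then $D\ge\sum_\ell\E Z_\ell$, and $D\ge T+1-\sum_\ell\E e_\ell\ge T+1-2D/|\mathbb F|$. Thus $D\ge(T+1)(1-2/|\mathbb F|)\ge T+\frac12$.
\end{proof}

\subsection{From Covering Programs to Auctions}

Take a covering program and put $b_j=M$ for each coin. Add a new first decision $z_0$, with $b_0=M$, to every clause. We continue to write $\cost$ for the value of the original program. If $z_0$ is fixed at $y\in[0,1]$, the least expected cost of the other decisions and the penalties is $(1-y)\cost$. Indeed, decisions above $1-y$ are useless, a coin equal to $2$ covers its clauses for every $y$, and everything else scales. Let
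\[
B=\sum_{j=0}^nb_j+\sum_g|C_g|,\qquad B'=\sum_{j=1}^nb_j+M,\qquad\delta=\frac1{400B^2}.
\]

The auction has one bidder for each variable and one for each clause. It begins with one day for each variable $j=0,\dots,n$, in order. Then comes one day for each pair $(g,j)$ with $j\in C_g$. So $k\le B$. All values are $0$ except those in the following table.
\[
\begin{array}{l|l|c|c|c}
\text{day}&\text{bidder}&\Pr[\text{low}]&\text{low value}&\text{high}-\text{low}\\\hline
\text{variable }0&0&\delta&M/(2\delta)&M/(1-\delta)\\
\text{decision }j\ge1&j&\delta&b_j/\delta&b_j/(1-\delta)\\
\text{coin }j&j&1/2&2b_j&2b_j\\
(g,j)&\text{clause bidder }g&\delta&1/\delta&1/(1-\delta)\\
(g,j)&j&1-\delta&1/\delta&(1-\delta)/\delta^2
\end{array}
\]

Let $W=\sum_t\E\max_\kappa v^\kappa_t$. For a weight process made of updates, define the \emph{discount} of day $t$ as
\[
d_t=\E\big[\max_\kappa v_t^\kappa-\max(0,\vv^1_t,\dots,\vv^m_t)\bigm|v_{<t}\big].
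\]
By Theorem~\ref{thm:main}, $\OPT$ is $W$ minus the largest expected total discount.

We compute the discounts from~\eqref{eq:two}. On variable $j$'s day, let $y_j\in[0,1]$ be the weight that bidder $j$ receives after a high report. We may assume that his weight is still $1$ when that day begins: lowering a weight on a day when the value is surely $0$ can be postponed without raising any virtual value. The discount is $M/2-M(y_0-\frac12)^+$ for $j=0$, and $b_j(1-y_j)$ for $j\ge1$.

On day $(g,j)$, let $e$ and $e'$ be the amounts by which a high report would lower the weights of $g$ and $j$. Their low virtual values are $(1-e)/\delta$ and $(1-e')/\delta$. The highest value and the highest virtual value agree unless both bidders are low. So the discount is $(1-\delta)\min(1,e,e')$. In particular, $0\le\sum_td_t\le B$ always.

\begin{lemma}\label{lem:discount}
For given $y_0$, the largest expected total discount of the days after the first is within $1/100$ of $B'-(1-y_0)\cost$.
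\end{lemma}
\begin{proof}
Call a history \emph{ordinary} if none of the outcomes of probability $\delta$ in the table occurs. A full history fails to be ordinary with probability at most $2k\delta$. Conditioning on an ordinary history therefore changes the expected total discount by at most $2k\delta B$. Under this conditioning, the only remaining randomness is the coin bidders' values on their variable days, and these stay independent and uniform. Read a low value as $z_j=2$ and a high value as $z_j=0$.

\emph{Upper bound.} Given a weight process, set $z_j=y_j$ for each decision, including $j=0$. On ordinary histories this is a policy. After its own day, the weight of variable bidder $j$ is at most $\tilde z_j$, where $\tilde z_j=z_j$ for a decision and $\tilde z_j=z_j+y_j$ for a coin. Afterwards it grows by a factor of at most $1/(1-\delta)$ per day. So on day $(g,j)$ we have $e'\le(1+2k\delta)\tilde z_j$. Clause bidder $g$ is high on all his days, so his amounts $e$ sum to at most $1$. The days of clause $g$ thus have total discount at most
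\[
\min\Big(1,\sum_{j\in C_g}z_j\Big)+\sum_{\text{coins }j}y_j+2k\delta .
\]
Sum over the $M$ clauses and add the terms $b_j(1-y_j)$ for $j\ge1$. The terms $y_j$ of the coins cancel because $b_j=M$. What remains is $B'+2k\delta M$ minus the cost of the decisions $j\ge1$ and the penalties. Its expectation is at most $B'-(1-y_0)\cost+2k\delta M$.

\emph{Lower bound.} Take an optimal policy for $z_0=y_0$. Use updates that preserve the mean weight. On ordinary histories, set $y_j=z_j$ for decisions and $y_j=0$ for coins. On day $(g,j)$, let $e'$ be the whole weight of $j$, which is at least $z_j$. Let $e$ be the smaller of $z_j$ and the weight of $g$. The days of clause $g$ then have total discount $(1-\delta)\min(1,\sum_{j\in C_g}z_j)$. The expected total is at least $B'-(1-y_0)\cost-\delta M$.

In both directions the overall error is at most $4\delta B^2=1/100$.
\end{proof}

\begin{theorem}\label{thm:hard}
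There is a polynomial $P$ such that the following tasks are PSPACE-hard on instances of size $N$, with $\epsilon=1/P(N)$:
\begin{enumerate}
\item[(i)] estimating $\OPT$ within a factor $1\pm\epsilon$;
\item[(ii)] finding the first day's allocation probabilities, on the support, of some feasible mechanism with revenue at least $(1-\epsilon)\OPT$.
\end{enumerate}
This holds even if every distribution has at most two support points, at most two bidders have non-zero values on each day, and all input numbers are ratios of integers bounded by $P(N)$. Conversely, on every finitely supported instance, $\OPT$ can be computed to additive error $2^{-\ell}$ in space polynomial in $N$ and $\ell$.
\end{theorem}
\begin{proof}
Deciding quantified $3$-CNF formulas is PSPACE-complete. Apply the construction above to the program of Lemma~\ref{lem:cover}. The resulting instance has the stated restrictions. The number $W\ge\OPT$ is polynomially bounded and easy to compute. Choose $P$ so large that $\epsilon W\le1/20$, and let $W'=W-M/2-B'$. By Lemma~\ref{lem:discount}, $\OPT$ is within $1/100$ of
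\[
W'+\min_{y_0\in[0,1]}\Big\{M\big(y_0-\tfrac12\big)^++(1-y_0)\cost\Big\}=W'+\tfrac12\cost ,
\]
where we used $\cost\le M$. An estimate as in (i) determines $\cost$ within $2(\frac1{20}+\frac1{100})<\frac14$. This decides the formula.

For (ii), take a feasible mechanism, and let $X$ be the probability that bidder $0$ gets the first item after a low report. His low virtual value is $M(y_0-\frac12)/\delta$. Apply Lemma~\ref{lem:identity} with the best weights for a given $y_0$. Use the first inequality of Lemma~\ref{lem:static} on the first day and $L_t\le V_t$ on the others. With Lemma~\ref{lem:discount}, this gives
\[
\Rev\le W'+M\big(y_0-\tfrac12\big)X+(1-y_0)\cost+\tfrac1{100}.
\]
Taking the smaller of the bounds for $y_0=0$ and $y_0=1$, we get
\[
\Rev\le\OPT-\tfrac12|MX-\cost|+\tfrac2{100}.
\]
If $\Rev\ge(1-\epsilon)\OPT$, then $|MX-\cost|\le2(\frac1{20}+\frac2{100})<\frac14$. So $X$ decides the formula.

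For the upper bound, the updates for a weight $\lambda$ on a support $a_1<\dots<a_n$ are the functions
\[
\mu(v)=\lambda\sum_j\omega_j\,\frac{\one\{v\le a_j\}}{\Pr[v\le a_j]},\qquad\omega\ge0,\quad\sum_j\omega_j\le1 .
\]
Weights never exceed $f_{\min}^{-k}$, where $f_{\min}$ is the least probability in the input. By the definition of $V_t$ and the Lipschitz bound of Lemma~\ref{lem:Phi}, rounding every $\omega_j$ down to $\ell'$ bits changes the objective in~\eqref{eq:Phi} by at most $2^{\mathrm{poly}(N)-\ell'}$. Take $\ell'=\ell+\mathrm{poly}(N)$ and evaluate the recursion depth first. At each level, enumerate the rounded vectors $\omega$ and sum over the value profiles one at a time, keeping polynomially many bits. Each weight is a product of at most $k$ rationals of polynomial length. The depth is $k$ and the errors of the levels add, so polynomial space suffices.
\end{proof}

\appendix
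\section{Promised Utilities and an FPTAS}\label{app}

This appendix repairs the promised-utility recursion of~\cite{ADH16} for finite supports, which gives one explicit way to break the ties in Theorem~\ref{thm:main}. It also adapts the discretization of~\cite{ADH16,MPTZ16} to several bidders. Reports are confined to the supports, which have at most $n$ points.

For $c\in\mathbb R^m_+$, let $G_t(c)$ be the largest expected surplus of a feasible mechanism for days $t,\dots,k$ that gives the bidders expected utilities $c$. Let $G_{k+1}=0$. Gifts show that $G_t$ is non-decreasing, and $\OPT=\max_c\{G_1(c)-\sum_\kappa c^\kappa\}$. We have
\begin{equation}\label{eq:G}
G_t(c)=\max_{x,\;c'\ge0}\ \E\big[v\cdot x(v)+G_{t+1}(c'(v))\big].
\end{equation}
The maximum is subject to $\E c'(v)=c$ and $u^\kappa(a)\ge u^\kappa(a')+(a-a')X^\kappa(a')$, where $u^\kappa(a)=\E[c'^\kappa(v)\mid v^\kappa=a]$.

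Indeed, a feasible mechanism gives a solution with $c'=s_t+U_t\ge U_t$ and at least the same surplus. Conversely, given a solution, charge $v^\kappa x^\kappa(v)$ and continue with an optimal mechanism for the promises $c'(v)$, paying them out if $t=k$. The recursion of~\cite{ADH16} adds the restriction $c'^\kappa(v)=u^\kappa(v^\kappa)$, which Example~\ref{ex} shows is costly.

\begin{theorem}
On finitely supported instances of size $N$, a feasible mechanism with revenue at least $(1-\epsilon)\OPT$ can be computed in time $(N/\epsilon)^{O(m)}$.
\end{theorem}
\begin{proof}
Let $S^\kappa=\sum_t\E v^\kappa_t$ and $\bar S=\sum_\kappa S^\kappa$. Posting a price to one bidder on each day shows that $\OPT\ge\bar S/(mn)$. By Lemma~\ref{lem:pay}, $G_t(c)=G_t(c\wedge S)$, where $\wedge$ is the coordinatewise minimum. Put $\delta=\epsilon\bar S/(3km^2n)$, and use the grid of multiples of $\delta$ in $[0,\bar S+(k+1)\delta]^m$. It has $(N/\epsilon)^{O(m)}$ points.

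Let $\tilde G_{k+1}=0$. At a grid point, define $\tilde G_t$ by~\eqref{eq:G}, with $G_{t+1}(c'(v))$ replaced by the expectation of $\tilde G_{t+1}$ under a chosen lottery over grid points whose mean is at most $c'(v)$. This is a linear program of size $(N/\epsilon)^{O(m)}$. Round its value down to a multiple of $\delta$.

We claim that $\tilde G_t(e)\ge G_t(c)-(k+1-t)\delta$ for every grid point $e\ge c\wedge S+(k+1-t)\delta\one$. Take an optimal solution of~\eqref{eq:G} at $c\wedge S$, and add the constant vector $e-c\wedge S$ to its promises $c'(v)$. This preserves the incentive constraints. Let the lottery at $v$ be the single grid point obtained by rounding up $c'(v)\wedge S+(k-t)\delta\one$. That point is at most the enlarged promise, so the claim follows by backward induction. Consequently, some grid point $e$ has
\[
\tilde G_1(e)-\sum_\kappa e^\kappa\ge\OPT-k\delta-m(k+1)\delta\ge(1-\epsilon)\OPT .
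\]

Start at the best such state $e$. On each day, allocate according to the solution of the linear program at the current state. Give the bidders stage utilities equal to $c'(v)$ minus the mean of the lottery, and draw the next state from the lottery. Pay out the final state on the last day. The incentive and participation constraints hold at every state, so they also hold after averaging over the draws. The expected surplus is at least $\tilde G_1(e)$, and the expected utilities are $e$.
\end{proof}

\end{document}
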